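\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\PN}{\mathbb{P}^{N,\an}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Fph}{F_{\mathrm{ph}}}
\newcommand{\Fh}{F_{\mathrm{harm}}}
\DeclareMathOperator{\ord}{ord}
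\DeclareMathOperator{\red}{red}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

\title{Non-Archimedean Fatou components are Stein}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Fatou component of an endomorphism of the Berkovich projective space is a Stein space. The result holds in every dimension and every characteristic. It is the non-Archimedean counterpart of a theorem of Forn\ae ss--Sibony and Ueda, and settles a problem raised by Chambert-Loir and by Rodr\'iguez V\'azquez. The same conclusion holds for the pluriharmonic locus of any continuous semipositive metric on $\cO(1)$. We deduce that Julia sets are connected in dimension at least two. We also show that analytic maps from a boundaryless space of any dimension to the Fatou set form a normal family.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
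\tableofcontents

\section{Introduction}

Two general theorems describe the Fatou components of a non-invertible endomorphism of $\mathbb{P}^N_\C$: they are Stein manifolds \cite{FS,Ueda}, and they are hyperbolically imbedded \cite{Ueda}. The first one is proved in two steps. The Fatou set is the locus where the Green function is pluriharmonic, so it is pseudoconvex. One then applies the solution of the Levi problem in projective space \cite{Takeuchi}, which relies on the distance to the boundary.

The purpose of this paper is to establish these theorems in Berkovich geometry. Throughout, $k$ is an algebraically closed field, complete for a nontrivial non-Archimedean absolute value. We make no assumption on its characteristic or on its residue field $\tilde k$.

\medskip

Let $f:\PN\to\PN$ be an endomorphism of degree $d\ge2$ with homogeneous lift $F$. Kawaguchi and Silverman \cite{KS} studied its Green function $G_f=\lim d^{-n}\log|F^n|$. Chambert-Loir introduced strongly pluriharmonic functions, and asked whether Berkovich Fatou components are Stein \cite[\S 2.4]{CL}. Rodr\'iguez V\'azquez \cite{RV} defined the \emph{harmonic Fatou set} $\Fh(f)$ as the locus where $G_f$ is strongly pluriharmonic. She conjectured that its components are Stein in the sense of Kiehl \cite{Kiehl}, and showed as evidence that they contain no complete curve.

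Gubler and Rabinoff \cite{GR} have since developed a weaker notion: a function is \emph{pluriharmonic} if it is harmonic along every analytic curve. We write $\Fph(f)\supseteq\Fh(f)$ for the locus where $G_f$ is pluriharmonic. Our main result applies to both sets.

\begin{thmx}\label{thm a}
Let $f$ be an endomorphism of $\PN$ of degree at least $2$. Every connected component of $\Fh(f)$, and every connected component of $\Fph(f)$, is a Stein space.
\end{thmx}

No periodicity is assumed. By Kiehl's theorems, coherent sheaves on a Fatou component are therefore globally generated and have no higher cohomology. The statement includes the fact that Fatou components are $\sigma$-compact, which is not true of every connected open subset of $\PN$.

Theorem \ref{thm a} is a special case of a result in pluripotential theory.

\begin{thmx}\label{thm b}
Let $G$ be a continuous semipositive metric on the line bundle $\cO(1)$ over $\PN$. Every connected component of the pluriharmonic locus of $G$ is Stein, and so is every connected component of its strongly pluriharmonic locus.
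\end{thmx}

In dimension one, Julia sets are often Cantor sets. As in the complex setting, this cannot happen in higher dimension.

\begin{thmx}\label{thm c}
If $N\ge2$, the Julia sets $\PN\setminus\Fh(f)$ and $\PN\setminus\Fph(f)$ are connected.
\end{thmx}

We next turn to hyperbolicity. It is proved in \cite{RV} that maps from an open subset of $\mathbb{P}^{1,\an}$ to a Fatou component form a normal family. The case of an arbitrary basic tube as source is left open there. We remove the restriction.

\begin{thmx}\label{thm d}
Let $Y$ be a good, reduced, $\sigma$-compact and boundaryless $k$-analytic space. Every sequence of analytic maps $g_n:Y\to\Fph(f)$ has a subsequence converging pointwise to a continuous map $Y\to\PN$.
\end{thmx}

\medskip

Let us describe the proof of Theorem \ref{thm b}. The distance to the boundary is of little help, since it is constant on the rigid points of an open polydisk. We use instead the Green function with a pole at a rigid point $o$ of the component,
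\[
g(x)=\sup_s\ \frac1{\ord_o s}\log\frac{|s(x)|_G}{\|s\|},
\]
where $s$ runs over the homogeneous polynomials of \emph{all} degrees that vanish at $o$. Such a supremum is a priori only lower semicontinuous.

The key step (Theorem \ref{thm green}) shows that finitely many polynomials compute $g$, up to a prescribed error, at all points of radius at least $\delta$. Indeed, out of a polynomial that does much better than a well chosen finite family, a determinant estimate produces another one with twice the order of vanishing and only slightly larger degree. This cannot go on forever.

A dimension count then shows that, if $G$ is invariant under the linear maps $\delta$-close to the identity, it is pluriharmonic wherever the Green function is negative. We thus obtain continuous exhaustion functions, and convert them into analytic functions by Fujita's vanishing theorem. The strongly pluriharmonic locus requires a further argument, based on torsion line bundles on the special fibre.

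\medskip

Several of our tools are classical. Minimal norms of monic polynomials go back to Zaharjuta \cite{Zaharjuta}, see also \cite{WN}. The thickening of points is Berkovich's multiplication by a peaked point \cite[\S 5.2]{Berk}. The dimension count is Siegel's argument for the algebraic dependence of meromorphic functions, and \S\ref{section stein} follows the contraction theorems of Artin and Fujiki \cite{Artin,Fujiki}.

\medskip

The paper is organized as follows. Section \ref{section facts} gathers preliminaries. In Section \ref{section green} we prove the continuity of the Green function, and in Section \ref{section exhaustion} we show that it is an exhaustion. The two halves of Theorem \ref{thm b} are proved in Sections \ref{section stein} and \ref{section strong}. Section \ref{section dynamics} contains the proofs of Theorems \ref{thm a}, \ref{thm c} and \ref{thm d}.

\section{General facts on metrics and Stein spaces}\label{section facts}

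\subsection{Pluriharmonic functions}

Following \cite{GR}, an upper semicontinuous function on an analytic space is \emph{psh} if its pullback to every smooth curve, over every complete extension of $k$, is subharmonic in the sense of \cite{Thuillier}. A function $u$ is \emph{pluriharmonic} if $u$ and $-u$ are psh. It is \emph{$\R$-PL} if, locally for the G-topology, it is a real linear combination of functions $\log|a|$ with $a$ invertible. We use the following results of \cite{GR}.

\begin{enumerate}
\item[(P1)] Psh functions are stable under pullback, base change, maxima, positive linear combinations and locally uniform limits. They include $\log|a|$ for $a$ analytic.
\item[(P2)] A psh function attaining its maximum on a connected boundaryless space is constant. On an affinoid space, a psh function attains its maximum on the Shilov boundary. In particular, pluriharmonic functions on a closed polydisk are constant.
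\item[(P3)] Pluriharmonic functions on a compact analytic space form a finite dimensional vector space.
\item[(P4)] An $\R$-PL function is psh if and only if its residue line bundle at each point is nef.
\item[(P5)] Two points of a connected boundaryless space can be joined, after a base change, by a finite chain of interiors of compact analytic curves.
\end{enumerate}

A function is \emph{strongly pluriharmonic} if it is locally a uniform limit of functions $b\log|a|$, with $b\in\R$ and $a$ invertible. By (P3), this means that it is a finite real linear combination of such functions in a neighbourhood of each point.

\subsection{Metrics and models}\label{section models}

A \emph{form} is a homogeneous element of $k[T_0,\dots,T_N]$. On $\A^{N+1,\an}\setminus\{0\}$ put $|x|=\max|T_i(x)|$. A \emph{metric of degree $m$} is a function $\varphi$ on this space such that $\varphi-m\log|\cdot|$ descends to a continuous function on $\PN$.

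A \emph{Fubini--Study metric}, or FS metric, is one of the form $\varphi=\log\max_{0\le i\le r}|s_i|$, where the $s_i$ are forms of the same degree without common zeros. A $\Q$-FS metric is a positive rational multiple of an FS metric. A metric $G$ of degree one is \emph{semipositive} if it is a uniform limit of $\Q$-FS metrics of degree one.

We fix such a metric $G$. For a form $s$ of degree $m$ we set
\[
|s|_G=|s|\,e^{-mG},\qquad \|s\|=\sup_{\PN}|s|_G .
\]
Let $\cF(G)$ be the largest open subset of $\PN$ on which the local potentials $G-\log|T_i|$ are pluriharmonic. Let $\cF_s(G)\subseteq\cF(G)$ be the largest one on which they are strongly pluriharmonic.

Given an FS metric $\varphi$ as above and a point $x$, we denote by
\[
\tilde\varphi(x)\in\mathbb{P}^r\big(\widetilde{\cH(x)}\big)
\]
the reduction of $[s_0(x):\dots:s_r(x)]$. If a point of $\mathbb{P}^r$ is defined over the function field of a curve, its height $\hgt$ is the degree of the corresponding map from the curve to $\mathbb{P}^r$. By the slope formula \cite{Thuillier}, the Laplacian of $\varphi$ on a smooth analytic curve over an algebraically closed field is a locally finite sum of Dirac masses at type II points $y$. The mass at $y$ is $\hgt\tilde\varphi(y)$.

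A \emph{model} is a flat projective $k^\circ$-scheme $\cX$ with generic fibre $\mathbb{P}^N$. The reduction map $\red$ from $\PN$ to its special fibre is surjective, and the preimage $]Z[$ of a closed subset $Z$ is open. The metric $\varphi$ is \emph{determined} on $\cX$ if $[s_0:\dots:s_r]$ extends to a morphism $\cX\to\mathbb{P}^r_{k^\circ}$. We then write $\cL_\varphi$ for the pullback of $\cO(1)$. If $\red(x)$ is the generic point of a curve, the degree of $\cL_\varphi$ on this curve is $\hgt\tilde\varphi(x)$.

A \emph{model function} is a difference $\theta=\varphi_1-\varphi_2$ of FS metrics of the same degree. If they are determined on $\cX$, we put $\cO(\theta)=\cL_{\varphi_1}\otimes\cL_{\varphi_2}^{-1}$. This is a fractional ideal whose local generators $u$ satisfy $|u|=e^\theta$.

\subsection{Thick points}\label{section thick}

Let $\varpi\in k$ with $\delta=|\varpi|\in(0,1)$, and let $\Gamma_\delta$ be the group of matrices $1+\varpi Z$ with $Z\in M_{N+1}(k^\circ)$. Viewing the entries of $Z$ as indeterminates, write
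\[
s^\sharp(Z,T)=s\big((1+\varpi Z)T\big)=\sum_J s_J(T)Z^J .
\]
The formula $|s(x^\delta)|=\max_J|s_J(x)|$ defines a point $x^\delta$, which depends continuously on $x$. It is the image, under $Z\mapsto(1+\varpi Z)x$, of the Gauss point of the unit polydisk over $\cH(x)$. We have $(\gamma x)^\delta=x^\delta$ for $\gamma\in\Gamma_\delta$. Since $\tilde k$ is infinite, $x^\delta$ lies in the closure of $\Gamma_\delta x$. Points of the form $x^\delta$ are called \emph{$\delta$-thick}.

\begin{lemma}\label{lemma thick}
There is a constant $C_1=C_1(G,\delta)>0$ such that $|s(y)|_G\ge e^{-C_1\deg s}\|s\|$ for every form $s$ and every $\delta$-thick point $y$.
\end{lemma}

\begin{proof}
Write $y=x^\delta$ and $m=\deg s$, and choose $i$ with $|T_i(x)|=|x|$. Set all columns of $Z$ equal to zero except the $i$-th one, $Z_i$. The part of degree $m$ in $Z_i$ of $s^\sharp$ is then $(\varpi T_i)^m s(Z_i)$. Hence $|s(y)|$ is at least $\delta^m|y|^m$ times the Gauss norm of $s$. The lemma follows because $G-\log|\cdot|$ is bounded.
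\end{proof}

If $\varphi$ is an FS metric, so is $x\mapsto\varphi(x^\delta)$. Therefore
\[
G_\delta(x):=G(x^\delta)
\]
is a semipositive metric. It is $\Gamma_\delta$-invariant and satisfies $G_\delta\ge G$.

\begin{lemma}\label{lemma reduction}
Let $\Omega$ be a component of $\cF(G)$, let $o\in\Omega(k)$, and let $K\subset\Omega$ be compact. For all small $\delta$, there is a component $\Omega_\delta$ of $\cF(G_\delta)$ containing $o$ and $K$. Moreover $G=G_\delta$ on $\Omega_\delta$, so that $\Omega_\delta\subseteq\Omega$.
\end{lemma}

\begin{proof}
Choose a connected and relatively compact open subset $V$ of $\Omega$ containing $o$ and $K$. By compactness, if $\delta$ is small then for each $x\in V$ the map $Z\mapsto(1+\varpi Z)x$ sends the unit polydisk over $\cH(x)$ into $\Omega$. The pullback of $G$ by this map is constant by (P2). Thus $G_\delta=G$ on $V$, and $V$ lies in a component $\Omega_\delta$ of $\cF(G_\delta)$. On $\Omega_\delta$ the function $G-G_\delta$ is psh, nonpositive, and zero at $o$. It vanishes identically by (P2).
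\end{proof}

\subsection{Stein spaces}

Following Kiehl, we call an open subset of $\PN$ \emph{Stein} if it is exhausted by affinoid domains $V_1\subseteq V_2\subseteq\cdots$, where each $V_n$ is a Weierstrass domain in $V_{n+1}$. Equivalent definitions are discussed in \cite{MP}.

For a compact subset $K$ of an analytic space $V$, let
\[
\widehat K_V=\{x\in V:\ |a(x)|\le\sup\nolimits_K|a|\ \text{ for all }a\in\cO(V)\}.
\]
If $W$ is affinoid, then $\widehat K_W$ has a basis of neighbourhoods that are Weierstrass domains in $W$. Hence functions analytic near $\widehat K_W$ are uniform limits on $\widehat K_W$ of elements of $\cO(W)$. Connected components of Weierstrass domains are again Weierstrass domains, so $\widehat K_W$ is connected whenever $K$ is.

\begin{lemma}\label{lemma polyhedra}
Let $V$ be an open subset of $\cF(G)$, and let $K\subset V$ be a compact set with $\widehat K_V$ compact. Then $K$ is contained in an affinoid domain of $V$.
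\end{lemma}

\begin{proof}
Let $V'$ be a relatively compact open neighbourhood of $\widehat K_V$ in $V$. There are $a_1,\dots,a_r\in\cO(V)$ with $\max|a_i|<1$ on $K$ and $\max|a_i|>1$ on the topological boundary of $V'$. The domain $W=V'\cap\{\max|a_i|\le1\}$ is compact and $V'$ is boundaryless. Hence $(a_1,\dots,a_r)$ is a proper map from $W$ to the closed unit polydisk.

Its fibres are projective by GAGA. They contain no curve, since $\cO(1)$ has positive degree on a complete curve whereas $G$ is harmonic along it. The map is thus proper with finite fibres, hence finite, and $W$ is affinoid.
\end{proof}

\begin{lemma}\label{lemma criterion}
Let $V\subseteq\PN$ be open, connected and $\sigma$-compact. Suppose that for every connected compact set $K\subset V$ there is a compact set $K^*\subset V$ with the following property: every compact subset of $V$ is contained in an affinoid domain $W$ such that $K\subseteq W\subseteq V$ and $\widehat K_W\subseteq K^*$. Then $V$ is Stein.
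\end{lemma}

\begin{proof}
Exhaust $V$ by connected compact sets $K_n$ such that $K_n^*$ lies in the interior of $K_{n+1}$. Choose an affinoid domain $W_n\supseteq K_{n+2}$ in which the hull of $K_n$ is contained in $K_n^*$. There is a Weierstrass domain $V_n$ of $W_n$ with $K_n\subseteq V_n\subseteq K_{n+1}$. Since $V_n\subseteq V_{n+1}\subseteq W_n$, it is also a Weierstrass domain of $V_{n+1}$.
\end{proof}

\section{The Green function with a pole}\label{section green}

Fix a rigid point $o\in\cF(G)$. After a change of coordinates in $\mathrm{GL}_{N+1}(k^\circ)$ we have $o=[1:0:\dots:0]$. By (P2), after adding a constant to $G$, we may assume that $G=\log|T_0|$ on a polydisk
\[
B=\{|z_1|\le1,\dots,|z_N|\le1\},\qquad z_i=\frac{T_i}{\varrho\, T_0},\qquad \varrho\in k,\quad 0<|\varrho|<1 .
\]
For a nonzero form $s$ vanishing at $o$, put
\[
g_s=\frac1{\ord_o s}\log\frac{|s|_G}{\|s\|}\le0 .
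\]
Let $g$ be the supremum of all the $g_s$. For a finite set $\Sigma$ of such forms, let $g_\Sigma=\max_{s\in\Sigma}g_s$.

\begin{theorem}\label{thm green}
For every $\delta$ and every $\eta>0$, there is a finite set $\Sigma$ such that $g\le g_\Sigma+2\eta$ at all $\delta$-thick points. In particular, the function $x\mapsto g(x^\delta)$ is continuous on $\PN$.
\end{theorem}

\subsection{Monic forms}

Order $\N^N$ by total degree, and then lexicographically. A form $s$ of degree $m$ is \emph{monic of exponent $\nu$} if the lowest term of $s/T_0^m$ is $z^\nu$. In that case $\ord_o s=|\nu|\le m$, and $\|s\|\ge1$ by Cauchy's inequality on $B$. For $|\nu|\le m$ we set
\[
w(m,\nu)=\inf\{\log\|s\|:\ s\text{ monic of degree $m$ and exponent }\nu\}\ge0 .
\]

We need two families of monic forms. The monomial $\mu_\nu=T_0^{|\nu|}z^\nu$ satisfies $\log\|\mu_\nu\|\le A|\nu|$ for some constant $A\ge0$. There are also monic forms $\tau_n$ of degree $n$ and exponent $0$ with
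\begin{equation}\label{eq tau}
\log\|\tau_n\|=o(n).
\end{equation}
Indeed, if an FS metric of degree $m$ is within $\epsilon m$ of $mG$, one of the forms defining it satisfies $\|s\|\le e^{2\epsilon m}|s(o)|_G$. It suffices to consider the forms $s^jT_0^i$ with $i<m$, and to let $\epsilon$ tend to $0$.

The next lemma says that products of finitely many forms nearly realize the numbers $w(m,\nu)$ on average. It is essential that the same finite set works for all ratios $m/\alpha$. Let $I(m,\alpha)$ be the set of $\nu\in\N^N$ with $\alpha\le|\nu|<2\alpha$ and $|\nu|\le m$.

\begin{lemma}\label{lemma products}
For every $\epsilon'>0$ there is a finite set $\Sigma$ with the following property. Let $M\ge1$, let $\alpha$ be a sufficiently large integer, depending on $M$, and let $\alpha\le m\le M\alpha$. Then for each $\nu\in I(m,\alpha)$ there are a monic form $b_\nu$ of degree $m$ and exponent $\nu$, and a real number $\omega_\nu$, such that
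\begin{enumerate}
\item[(i)] $\|b_\nu\|\le e^{\omega_\nu}$;
\item[(ii)] $|b_\nu(y)|_G\le e^{\omega_\nu+\alpha g_\Sigma(y)}$ at every $\delta$-thick point $y$;
\item[(iii)] $\sum_{\nu\in I(m,\alpha)}\big(\omega_\nu-w(m,\nu)\big)\le\epsilon'\alpha^{N+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a small $\epsilon>0$. Given a degree $m$ and an exponent $\nu\neq0$, put $\nu_0=m-|\nu|$. Call $(m,\nu)$ \emph{central} if $\nu_l\ge\epsilon|\nu|$ for $l=0,\dots,N$. To a monic form $s$ whose degree and exponent are central we attach the vector
\[
v(s)=\Big(\frac{\nu_0}{|\nu|},\dots,\frac{\nu_N}{|\nu|},\ \epsilon+\frac{\log\|s\|}{|\nu|}\Big)\in[\epsilon,\infty)^{N+2}.
\]
Every subset of $\N^{N+2}$ has finitely many minimal elements. Apply this to the integer parts of the vectors $\log_{1+\epsilon}(v(s)/\epsilon)$. We obtain a finite set $\Sigma$ of such forms with the property that, for each $s$ as above, some $\sigma\in\Sigma$ satisfies
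\begin{equation}\label{eq dickson}
v(\sigma)\le(1+\epsilon)\,v(s)\quad\text{coordinatewise.}
\end{equation}
We add $T_1$ to $\Sigma$, so that $-C_1\le g_\Sigma\le0$ at $\delta$-thick points by Lemma \ref{lemma thick}. Put $C=3(1+A+C_1)$.

Let $\nu\in I(m,\alpha)$, and suppose first that $(m,\nu)$ is central. Pick a monic form $s$ of this degree and exponent with $\log\|s\|\le w(m,\nu)+1$. Pick $\sigma$ as in \eqref{eq dickson} and denote its exponent by $\nu'$, with $\nu'_0=\deg\sigma-|\nu'|$. Let $j$ be the integer part of $|\nu|/((1+\epsilon)|\nu'|)$. Then $j\nu'_l\le\nu_l$ for $l=0,\dots,N$, so that
\[
b_\nu=\sigma^j\cdot\mu_{\nu-j\nu'}\cdot\tau_{\nu_0-j\nu'_0}
\]
is a monic form of degree $m$ and exponent $\nu$. For large $\alpha$ we have
\[
|\nu|-j|\nu'|\le3\epsilon\alpha,\qquad j\log\|\sigma\|\le w(m,\nu)+1+2\epsilon\alpha .
\]
The last factor of $b_\nu$ has norm $e^{o(\alpha)}$, by \eqref{eq tau} and because $m\le M\alpha$. Finally, at a $\delta$-thick point $y$,
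\[
\log\frac{|\sigma^j(y)|_G}{\|\sigma\|^j}\le j|\nu'|\,g_\Sigma(y)\le\alpha g_\Sigma(y)+3C_1\epsilon\alpha .
\]
Thus (i) and (ii) hold with $\omega_\nu=w(m,\nu)+C\epsilon\alpha$.

If $(m,\nu)$ is not central, take $b_\nu=\mu_\nu\tau_{\nu_0}$. Then (i) and (ii) hold with $\omega_\nu=C\alpha$.

There are at most $(2\alpha)^N$ exponents, and at most $(N+1)(2\epsilon\alpha+1)(2\alpha)^{N-1}$ of them are not central. The sum in (iii) is therefore at most $C'\epsilon\alpha^{N+1}$, where $C'$ depends only on $N$ and $C$. It remains to choose $\epsilon\le\epsilon'/C'$.
\end{proof}

\subsection{Proof of Theorem \ref{thm green}}

An ultrametric norm on a finite dimensional $k$-vector space $J$ induces a norm on $\det J$. For a subspace $J'$, the isomorphism $\det J\simeq\det J'\otimes\det(J/J')$ is isometric \cite[\S 2]{BE}. Consequently, let $N_1\le N_2$ be two norms with $N_2\ge e^tN_1$ on $J'$. Then the ratio of their determinants is at least $e^{t\dim J'}$.

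Choose $\kappa\in(0,1/2]$ with $(1+C_1)\kappa<\eta$. Let $\Sigma$ be given by Lemma \ref{lemma products} for some $\epsilon'<\kappa^{N+1}/N!$. Fix a $\delta$-thick point $y$ and put
\[
t=g_\Sigma(y)+\eta .
\]
If $t>-\eta$, then $g(y)\le0<g_\Sigma(y)+2\eta$. So assume that $t\le-\eta$. We shall prove that $g(y)\le t$.

Call a form $a$ \emph{bad} if $g_a(y)>t$, and set $r(a)=\deg a/\ord_oa$. We claim that from a bad form $a$ one can construct a bad form $a'$ with
\begin{equation}\label{eq descent}
r(a')\le\frac{r(a)+\kappa}{2}.
\end{equation}
Iterating would give a nonzero form with $r<1$, which is absurd. So the claim implies the theorem.

Replacing $a$ by a power changes neither $g_a$ nor $r(a)$. We may thus assume that $\alpha=\ord_oa$ is large enough for Lemma \ref{lemma products} to apply with $M=r(a)+1$. Put $D=\lfloor\kappa\alpha\rfloor$ and $m=\deg a+D$. Let $J$ be the space of forms of degree $m$ and order at least $\alpha$ at $o$, modulo those of order at least $2\alpha$.

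The classes of the $b_\nu$ form a basis of $J$. Let $N_1$ be the quotient norm of $\|\cdot\|$ on $J$, and define
\[
N_2\Big(\sum c_\nu b_\nu\Big)=\max|c_\nu|e^{\omega_\nu}.
\]
By (i) we have $N_1\le N_2$. Filter $J$ by the exponent of the lowest term. In the associated graded space, the class of $b_\nu$ has norm $e^{w(m,\nu)}$ for $N_1$ and $e^{\omega_\nu}$ for $N_2$. By (iii), the ratio of the determinants is at most $\exp(\epsilon'\alpha^{N+1})$.

Since $D<\alpha$, multiplication by $a$ embeds the space of forms of degree $D$ into $J$. This space has dimension at least $(\kappa\alpha)^N/N!$. By the choice of $\epsilon'$, the inequality $N_2\ge e^{\kappa\alpha}N_1$ cannot hold on all of it. So there is a nonzero form $p$ of degree $D$ with
\[
N_2(ap)\le e^{\kappa\alpha}N_1(ap)\le e^{\kappa\alpha}\|a\|\,\|p\| .
\]
Write $ap=b+a'$, where $b$ is a linear combination of the $b_\nu$ and $\ord_oa'\ge2\alpha$. By (i) and (ii),
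\[
\|a'\|\le e^{\kappa\alpha}\|a\|\,\|p\|,\qquad |b(y)|_G\le e^{(\kappa+g_\Sigma(y))\alpha}\|a\|\,\|p\| .
\]
On the other hand, $a$ is bad and $y$ is thick. Lemma \ref{lemma thick} gives
\[
|ap(y)|_G>e^{(t-C_1\kappa)\alpha}\|a\|\,\|p\|>|b(y)|_G .
\]
Hence $|a'(y)|_G=|ap(y)|_G$, and in particular $a'\ne0$. As $t\le-\eta$, we get
\[
\log\frac{|a'(y)|_G}{\|a'\|}>(t-\eta)\alpha\ge2t\alpha\ge t\ord_oa' .
\]
Thus $a'$ is bad. It has degree $m$ and order at least $2\alpha$, so it satisfies \eqref{eq descent}. \qed

\section{Exhaustion functions}\label{section exhaustion}

In this section we assume that $G=G_\delta$, with $\delta<|\varrho|$. By Lemma \ref{lemma reduction}, the results will apply to the metrics $G_\delta$ attached to an arbitrary $G$, for small $\delta$. We consider the continuous function
\[
h(x)=g(x^\delta)\le0 .
\]
It is the uniform limit of the functions $g_\Sigma(x^\delta)$. For every nonzero form $\sigma$, the function $\log|\sigma(x^\delta)|$ is an FS metric. Taking $M$ larger than $\deg\sigma/\ord_o\sigma$ for all $\sigma\in\Sigma$, we deduce the following.

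\begin{lemma}\label{lemma approx}
For every $\eta>0$ there is a $\Q$-FS metric $\Phi$, of some degree $M$, such that $|\Phi-MG-h|\le\eta$ on $\PN$.
\end{lemma}

Our aim is to prove that $G$ is pluriharmonic on $\{h<0\}$. To do so, we approximate $-G$ there by metrics of nonnegative curvature.

\begin{prop}\label{prop minus G}
Let $c,\eta>0$. There are FS metrics $\varphi$ and $\psi$ with $n=\deg\varphi-\deg\psi>0$ such that:
\begin{enumerate}
\item[(i)] $|\frac1n(\varphi-\psi)-G|\le\eta$;
\item[(ii)] if $h(x)\le-c$, then $\hgt\tilde\varphi(x)\le\hgt\tilde\psi(x)$ over any function field of a curve over which these two points are defined.
\end{enumerate}
\end{prop}

\begin{proof}
Fix an integer $j$ with $cj>C_1+1$, and put $q=j^N$. Let $\epsilon>0$ be small.

Choose an FS metric $\varphi$ of large degree $m$ with $|\varphi-mG|\le\epsilon m$. As $G=G_\delta$, we may replace $\varphi(x)$ by $\varphi(x^\delta)$, and so assume that $\varphi(x^\delta)=\varphi(x)$. We may also assume that $\varphi$ is defined by $N+1$ forms $t_0,\dots,t_N$. Indeed, the closure in $\mathbb{P}^r_{k^\circ}$ of the image of $[s_0:\dots:s_r]$ has special fibre of dimension $N$. A general linear projection to $\mathbb{P}^N_{k^\circ}$ is therefore defined on all of it.

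Put $D=\lceil2q\epsilon m\rceil$ and fix $i<l$. Since $(q+1)\binom{D+N}{N}>\binom{jD+N}{N}$, there are forms $p_0,\dots,p_q$ of degree $D$, not all zero, such that
\[
R=\sum_{a=0}^q p_a\,t_i^a\,t_l^{q-a}
\]
vanishes to order at least $jD$ at $o$. We scale them so that $\mu=\max\|p_a\|$ lies in $[e^{-1},1]$. By Lemma \ref{lemma thick},
\[
\psi_{il}(x)=\log\max_a|p_a(x^\delta)|=\log\max_{a,J}|p_{a,J}(x)|
\]
is an FS metric of degree $D$ with $|\psi_{il}-DG|\le(C_1+1)D$. Set $\psi=\sum_{i<l}\psi_{il}$. Since $q$ does not depend on $\epsilon$, property (i) holds when $\epsilon$ is small.

Suppose that $h(x)\le-c$ and let $y=x^\delta$. The definition of $g$ gives
\[
|R(y)|_G\le e^{-cjD}\|R\|\le e^{-cjD+q\epsilon m}\mu<e^{-C_1D-q\epsilon m}\mu .
\]
By Lemma \ref{lemma thick} again, $|R(y)|<e^{\psi_{il}(x)+q\varphi(x)}$. Now $|R(y)|$ is the Gauss norm of the polynomial
\[
R^\sharp=\sum_a p_a^\sharp\,(t_i^\sharp)^a(t_l^\sharp)^{q-a}\in\cH(x)[Z],
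\]
and $t_i^\sharp,t_l^\sharp$ have Gauss norm at most $e^{\varphi(x^\delta)}=e^{\varphi(x)}$. We divide the $p_a^\sharp$ by the largest of their coefficients, and $t_i^\sharp,t_l^\sharp$ by the largest of $t_0(x),\dots,t_N(x)$. Reducing, we obtain
\[
\sum_a\tilde p_a^\sharp\,(\tilde t_i^\sharp)^a(\tilde t_l^\sharp)^{q-a}=0\quad\text{in }\widetilde{\cH(x)}[Z].
\]
Let $Z^J$ be a monomial of least degree occurring in some $\tilde p_a^\sharp$. Its coefficient in this identity gives a nontrivial relation
\[
\sum_a\tilde p_{a,J}\,\tilde t_i^{\,a}\,\tilde t_l^{\,q-a}=0 .
\]
By Gauss's lemma, the height of a root of a binary form is at most the height of that form. Thus $\hgt[\tilde t_i:\tilde t_l]\le\hgt\tilde\psi_{il}(x)$ whenever $(\tilde t_i,\tilde t_l)\neq(0,0)$. Choosing $i$ with $\tilde t_i\neq0$, we conclude that
\[
\hgt\tilde\varphi(x)\le\sum_{l\ne i}\hgt[\tilde t_i:\tilde t_l]\le\hgt\tilde\psi(x).\qedhere
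\]
\end{proof}

\begin{cor}\label{cor exhaustion}
The open set $\{h<0\}$ is contained in $\cF(G)$. The component $\Omega$ of $\cF(G)$ containing $o$ is a component of $\{h<0\}$. In particular, $\Omega$ is exhausted by the compact sets $\Omega\cap\{h\le-c\}$ with $c>0$.
\end{cor}

\begin{proof}
Consider a smooth curve over an algebraically closed extension of $k$, mapped into $\{h<-c\}$. By \S\ref{section models} and Proposition \ref{prop minus G}(ii), the metric $\psi-\varphi$ has nonnegative Laplacian on it. Letting $\eta$ tend to $0$ shows that $-G$ is psh on $\{h<-c\}$. Since $G$ is psh, this proves the first assertion.

On $\Omega$ the function $h$ is psh, by Lemma \ref{lemma approx}, and it is nonpositive. The Schwarz lemma on $B$ gives $h(o)\le\log(\delta/|\varrho|)<0$. Hence $h<0$ on $\Omega$ by (P2), and the remaining assertions follow.
\end{proof}

\section{The pluriharmonic locus}\label{section stein}

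Let $G$ be again an arbitrary semipositive metric, $\Omega$ a component of $\cF(G)$, and $o\in\Omega(k)$. We write $h_\delta$ for the function of \S\ref{section exhaustion} attached to $G_\delta$. By Lemma \ref{lemma reduction} and Corollary \ref{cor exhaustion}, each compact subset of $\Omega$ lies in one of the compact sets
\[
\Omega_\delta\cap\{h_\delta\le-c\}\subset\Omega .
\]
Countably many values of $\delta$ and $c$ suffice, so $\Omega$ is $\sigma$-compact.

\subsection{Nef tubes}\label{section tubes}

Let $K'\subset\Omega$ be compact. Choose $\delta$ and $c$ such that $K'\subseteq\Omega_\delta\cap\{h_\delta\le-3c\}$. Choose $\Phi$ as in Lemma \ref{lemma approx}, and then $\varphi,\psi$ as in Proposition \ref{prop minus G}, both for the metric $G_\delta$. If the errors are small enough, the function
\[
\Phi+\frac Mn(\psi-\varphi)+2c
\]
differs from $h_\delta+2c$ by less than $c$. We may take $c$ in $\log|k^\times|$. A positive multiple $\theta$ of this function is then a model function, and
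\[
K'\subseteq\{\theta<0\}\subseteq\{h_\delta<-c\}.
\]

Let $\cX$ be any model on which $\varphi$, $\psi$, $\theta$ and $\max(\theta,0)$ are determined. The model function $\min(\theta,0)$ defines an invertible ideal $\cO(-E)$. The effective Cartier divisor $E$ is supported on the special fibre, and
\[
]E[\ =\{\theta<0\},\qquad \cO(-E)|_E\simeq\cO(\theta)|_E .
\]

The generic point of a curve in $E$ is the reduction of a point where $h_\delta<-c$. By Proposition \ref{prop minus G}(ii), the line bundle $\cL_\psi\otimes\cL_\varphi^{-1}$ is thus nef on $E$. It follows that $\cO(\theta)$ and $\cO(-E)$ are nef on $E$.

Let $\varphi_1$ be the FS metric given by a projective embedding of $\cX$. The model function
\[
\chi=n\varphi_1+(\deg\varphi_1)(\psi-\varphi)
\]
is such that $\cO(\chi)$ is ample on $E$.

We call $U=\Omega_\delta\,\cap\,]E[$ a \emph{nef tube}. It contains $K'$, it is open and closed in $]E[$, and it is relatively compact in $\Omega$.

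\subsection{Analytic functions on nef tubes}

Let $\widehat\cX$ be the formal completion of $\cX$ along $E$. Suppose that $E=\{u=0\}$ on an affine open subset of $\cX$. Sections of $\cO_{\widehat\cX}$ over this subset converge on the corresponding domains $\{|u|\le r\}$ with $r<1$. Hence a line bundle on $\widehat\cX$ induces an analytic line bundle on $]E[$. We give it the metric for which local generators have norm one.

\begin{lemma}\label{lemma sections}
There is an integer $n_0$ with the following property. For every line bundle $\cN$ on $\widehat\cX$ that is nef on $E$, there are finitely many analytic sections $a_i$ of $\cN$ over $]E[$ such that $\max|a_i|=e^{n_0\chi}$.
\end{lemma}

\begin{proof}
We have to show that $\cN(n_0\chi)$ is generated by global sections on $\widehat\cX$.

The scheme $E$ is projective and finitely presented over $k^\circ/\pi$ for some nonzero $\pi$ in the maximal ideal of $k^\circ$. This ring is a filtered union of Artinian local rings, and $E$ descends to one of them. The maximal ideal of the latter generates an ideal $(b)/(\pi)$ with $0<|b|<1$. The scheme $E'=E\otimes k^\circ/b$ then comes from a scheme over a field by base change. In particular it is flat over $k^\circ/b$.

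We apply Fujita's vanishing theorem \cite{Fujita} and Castelnuovo--Mumford regularity on $E\otimes\tilde k$. For $l$ larger than a bound independent of $\cN$, the bundle $\cN(l\chi)$ is globally generated there and has no higher cohomology. By flatness, the same holds on $E'$.

Algebras of finite presentation over $k^\circ$ are coherent. Hence each of the finitely many nonzero sheaves $b^i\cO_E/b^{i+1}\cO_E$ has a left resolution on $E'$ by finite sums of powers of $\cO(\chi)$. For a large $n_0$, independent of $\cN$, their twists by $\cN(n_0\chi)$ therefore have no higher cohomology. It follows that $\cN(n_0\chi)|_E$ is globally generated and has no higher cohomology.

This applies equally to the nef bundles $\cN(-jE)$ for all $j\ge0$. So the sections of $\cN(n_0\chi)$ over $E$ lift to every infinitesimal neighbourhood of $E$, and thus to $\widehat\cX$.
\end{proof}

\begin{cor}\label{cor functions}
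Let $\theta'$ be a model function determined on $\cX$, with $\cO(\theta')$ nef on $E$. Then $\theta'$ is a uniform limit on $U$ of functions $\frac1j\log\max|a_i|$ with $a_i\in\cO(U)$.
\end{cor}

\begin{proof}
Lemma \ref{lemma sections} for $\cN=\cO(j\theta')$ gives $\log\max|a_i|=j\theta'+n_0\chi$.
\end{proof}

\begin{prop}\label{prop hull}
Let $K\subset\Omega$ be compact and connected. There is a compact set $K^*\subset\Omega$ such that every compact subset of $\Omega$ lies in a nef tube $U\supseteq K$ with the following properties:
\begin{enumerate}
\item[(i)] the hull in $U$ of every compact subset of $U$ is compact;
\item[(ii)] $\widehat K_W\subseteq K^*$ for every affinoid domain $W$ with $K\subseteq W\subseteq U$.
\end{enumerate}
\end{prop}

\begin{proof}
Property (i) holds for every nef tube. Indeed, Corollary \ref{cor functions} applies to $\theta$, and the sets $U\cap\{\theta\le-r\}$ are compact for $r>0$.

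For (ii), choose $\delta_0$ and $c_0>0$ with $K\subseteq\Omega_{\delta_0}\cap\{h_{\delta_0}\le-5c_0\}$, and put
\[
K^*=\Omega_{\delta_0}\cap\{h_{\delta_0}\le-c_0\}.
\]
By Lemma \ref{lemma approx}, there is a $\Q$-FS metric $\Phi_0$ of degree $M_0$ with
\[
|\Phi_0-M_0G_{\delta_0}-h_{\delta_0}|\le c_0 .
\]
Since $G_{\delta_0}\ge G$, with equality on $K$, the function $u=\Phi_0-M_0G$ satisfies
\[
u\le-4c_0\ \text{ on }K,\qquad h_{\delta_0}\le u+c_0\ \text{ on }\PN .
\]

Now let $K'\supseteq K$ be compact in $\Omega$, and carry out the construction of \S\ref{section tubes}. Recall that $G=G_\delta$ on $U$. We may choose $\varphi$ and $\psi$ so accurately that
\[
\theta'=\Phi_0+\frac{M_0}n(\psi-\varphi)
\]
is within $c_0$ of $u$ on $U$. We may also choose $\cX$ so that a multiple of $\Phi_0$ is determined on it. Corollary \ref{cor functions} then applies to a multiple of $\theta'$.

Hence $\theta'\le-3c_0$ on $\widehat K_W$, which gives $u\le-2c_0$ and $h_{\delta_0}\le-c_0$ there. The set $\widehat K_W$ is connected, and $\Omega_{\delta_0}$ is a component of $\{h_{\delta_0}<0\}$. So $\widehat K_W\subseteq K^*$.
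\end{proof}

\subsection{Proof of Theorem \ref{thm b} for the pluriharmonic locus}

By Proposition \ref{prop hull}(i) and Lemma \ref{lemma polyhedra}, every compact subset of a nef tube lies in an affinoid domain of that tube. Proposition \ref{prop hull}(ii) then gives the hypothesis of Lemma \ref{lemma criterion}. Hence $\Omega$ is Stein. \qed

\section{The strongly pluriharmonic locus}\label{section strong}

Let $\Omega_s$ be a component of $\cF_s(G)$, let $o\in\Omega_s(k)$, and let $\Omega$ be the component of $\cF(G)$ containing $\Omega_s$. We fix a nef tube $U\ni o$ in $\Omega$, with the notation of \S\ref{section tubes}. Recall that the model $\cX$ may be replaced by any higher one. Let $V$ be the component of $\cF_s(G)\cap U$ containing $o$. The main point is to show that $V$ is holomorphically convex.

\subsection{An algebraic criterion}

The following is a case of a result of \cite[\S 7]{GR}. We recall the argument.

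\begin{lemma}\label{lemma PL}
A pluriharmonic function $u$ on an open subset of $\PN$ is $\R$-PL.
\end{lemma}

\begin{proof}
By \cite{Temkin17}, a strictly affinoid domain of $\PN$ has a quasi-\'etale covering by generic fibres of strictly semistable formal schemes. Being $\R$-PL descends along such a covering. Indeed, on adic spaces the covering is open, and it induces inclusions of finite index on value groups.

We may thus work on a formal scheme \'etale over $\{t_0\cdots t_r=a\}\times\A^{N-r}$, with a unique minimal stratum. The tube of a closed point is the product of an open polydisk with the preimage of an open simplex under $\log|t|$. By (P2), applied over a large field, $u$ depends only on $\log|t|$ on this tube. It is harmonic along monomial curves, so it is an affine function of $\log|t|$. By continuity, this affine function is the restriction of $u$ to the corresponding face of the skeleton. Hence a single affine function of $\log|t|$ agrees with $u$ on all these tubes. Their union is dense, and the lemma follows.
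\end{proof}

For $x\in U$, let $Z_x\subseteq E$ be the closure of $\red(x)$, and let $Z_x^\nu$ be its normalization. Recall that an algebraic group is \emph{anti-affine} if it has no nonconstant regular function. A connected algebraic group has a smallest normal subgroup with affine quotient, and this subgroup is smooth, connected and anti-affine \cite{Brion}.

\begin{prop}\label{prop picard}
After replacing $\cX$ by a higher model, there is an anti-affine subgroup $P$ of $\Pic^0(E_{\red})$ with the following property. A point $x\in U$ lies in $\cF_s(G)$ if and only if the pullback map $P\to\Pic(Z_x^\nu)$ is trivial.
\end{prop}

\begin{proof}
The metric $G_\delta$ agrees with $G$ on $U$, and it is pluriharmonic near the closure of $]E[$. By Lemma \ref{lemma PL}, this closure is covered by finitely many strictly affinoid domains $W_a$ on which
\[
mG_\delta=\sum_j\lambda_j\log|u_{a,j}| .
\]
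Here $m\ge1$ is an integer, and the real numbers $\lambda_0=1,\lambda_1,\dots$ are linearly independent over $\Q$. The section $u_{a,0}$ generates $\cO(m)$, and the other $u_{a,j}$ are invertible functions.

On $W_a\cap W_b$, the map $(\log|u_{a,j}/u_{b,j}|)_j$ takes values in the hyperplane $\sum\lambda_jv_j=0$. Its image is a finite union of polytopes with rational slopes, so it is finite. Thus each $|u_{a,j}/u_{b,j}|$ is locally constant. Fix a multiplicative section of $k^\times\to|k^\times|$. Dividing by the corresponding constants gives, for each $j$, a cocycle of functions of absolute value one.

On a high enough model, the $W_a$ are preimages of open subsets of the special fibre, and these cocycles consist of units. They define line bundles $\Lambda_j$ on $E_{\red}$. The residue line bundle of $mG_\delta$ at a point of $]E[$ is the pullback of $\sum\lambda_j\Lambda_j$. By (P4), this class has degree zero on every curve of $E$. As the $\lambda_j$ are independent, each $\Lambda_j$ is numerically trivial.

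Suppose that $x\in U\cap\cF_s(G)$. The residue line bundle at $x$ is then trivial. So each $\Lambda_j$ is torsion on some projective variety dominating $Z_x^\nu$, and hence on $Z_x^\nu$, by taking norms from a multisection.

Conversely, suppose that some power $\Lambda_j^l$ is trivial on $Z_x^\nu$. Lift a trivializing section to a section $v_j$ that is invertible near $x$. By Temkin's reduction of germs \cite{Temkin00}, each $|u_{a,j}^l/v_j|$ is constant on a neighbourhood of $x$ in $W_a$. If this holds for all $j$, then $x\in\cF_s(G)$.

After taking powers, the $\Lambda_j$ generate a Zariski dense subgroup of a connected algebraic subgroup $P'$ of $\Pic^0(E_{\red})$. We have shown that $P'$ satisfies the criterion of the statement. Let $P$ be its smallest subgroup with affine quotient. The image of $P'$ in $\Pic(Z_x^\nu)$ is an abelian variety, because $Z_x^\nu$ is normal. It therefore equals the image of $P$.
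\end{proof}

\begin{remark}
If $\tilde k$ is algebraic over a finite field, for instance if $k=\C_p$, then the $\Lambda_j$ are torsion. In this case $\cF_s(G)=\cF(G)$.
\end{remark}

Let $M\in P$ be a point of finite order $l$, invertible in $\tilde k$. It defines a $\mu_l$-torsor over $E_{\red}$, which lifts uniquely to $\widehat\cX$. We get a line bundle $\mathcal{M}$ on $\widehat\cX$ with a trivialization of $\mathcal{M}^l$, and a finite \'etale cover
\[
U_M=\{\tau\in\mathcal{M}:\ \tau^l=1\}\longrightarrow U .
\]

\begin{lemma}\label{lemma split}
The cover $U_M\to U$ has a section over $V$.
\end{lemma}

\begin{proof}
A compact subset of $V$ lies in $]Z[$, where $Z$ is a finite union of varieties $Z_x$ with $x\in V$. The kernel of $\Pic(Z)\to\prod\Pic(Z_x^\nu)$ is affine \cite[XII, Th\'eor\`eme 1.1]{SGA6}. The anti-affine group $P$ maps to this kernel, so $M$ is trivial on $Z$. As $Z$ is proper and reduced, the torsor is trivial over $Z$, and hence over $]Z[$. The cover thus splits over every relatively compact connected open subset of $V$ containing $o$. The sections taking a given value at $o$ glue.
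\end{proof}

\subsection{Holomorphic convexity}

We shall use a Schwarz lemma on $V$.

\begin{lemma}\label{lemma schwarz}
For every compact set $K\subset V$ there is $c>0$ such that
\[
\sup\nolimits_K|a|\le e^{-c\ord_oa}\sup\nolimits_V|a|
\]
for all bounded $a\in\cO(V)$.
\end{lemma}

\begin{proof}
Cover $K$ by finitely many affinoid domains. Their Shilov boundaries are finite, so we may assume that $K$ is a point $y$. We may also assume that $|a|\le1$.

By (P5), after a base change there are rigid points $x_0=o,x_1,\dots,x_r$, with $x_r$ above $y$, such that $x_{i-1}$ and $x_i$ lie on the image of a connected boundaryless curve $C_i$. We may take the $C_i$ smooth, with relatively compact images in $V$. Choose $\delta'$ so small that all $\Gamma_{\delta'}$-translates of these images stay in $V$, and that $V$ contains a polydisk of radius larger than $\delta'$ centered at $o$. Let $B_i$ be the polydisk of radius $\delta'$ centered at $x_i$.

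On $B_0$ we have $\log|a|\le-c_0\ord_oa$ for some $c_0>0$. Suppose that $\log|a|\le-\lambda$ on $B_{i-1}$. For $\gamma\in\Gamma_{\delta'}$, the function $\log|a\circ\gamma|$ is subharmonic and nonpositive on $C_i$. It is at most $-\lambda$ on a nonempty open subset that does not depend on $a$ or $\gamma$. Hence $\log|a(\gamma x_i)|\le-c_i\lambda$, where $c_i>0$ is a harmonic measure. Thus $\log|a|\le-c_i\lambda$ on $B_i$, and we conclude by induction.
\end{proof}

Embed $\cX$ in a projective space by forms $s_i$. If $\delta'$ is small, then in the notation of \S\ref{section thick} we have $|s_{i,J}|<\max_l|s_l|$ for all $J\ne0$. The image of the polydisk over $\cH(x)$ used to define $x^{\delta'}$ is then a connected set on which $\red$ is constant. By Proposition \ref{prop picard}, it lies in $V$ whenever $x$ does.

We fix such a $\delta'$. Then $V$ is stable under $\Gamma_{\delta'}$ and under $x\mapsto x^{\delta'}$, and $\Gamma_{\delta'}K$ is relatively compact in $V$ for every compact $K\subset V$. For $c>0$, set
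\[
S_c=\big\{x\in V:\ |a(x^{\delta'})|\le e^{-c\ord_oa}\sup\nolimits_V|a|\ \text{ for all bounded }a\in\cO(V)\big\}.
\]

\begin{prop}\label{prop closed}
The set $S_c$ is closed in $U$.
\end{prop}

\begin{proof}
The set $S_c$ is closed in $V$, and $V$ is closed in $U\cap\cF_s(G)$. So suppose that a point $x\in U\setminus\cF_s(G)$ lies in the closure of $S_c$. By Proposition \ref{prop picard}, the image of $P$ in $\Pic(Z_x^\nu)$ is a nonzero abelian variety. Fix a prime $\ell$ invertible in $\tilde k$. There are points $M\in P$ of $\ell$-power order whose images in $\Pic(Z_x^\nu)$ have arbitrarily large order. We obtain a contradiction by bounding this order.

Put $y=x^{\delta'}$, so that $\red(y)=\red(x)$. Since $\Omega$ is Stein, there is a section $t$ of $\cO(-1)$ on $\Omega$ with $t(y)\ne0$. By Lemma \ref{lemma thick}, there is a constant $C_2$ such that
\[
\sup\nolimits_V|t^Dp|\le e^{C_2D}\,|(t^Dp)(y)|
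\]
for every form $p$ of degree $D$. Let $u$ be a generator of $\cO(n_0\chi)$ at $\red(y)$, and put $C_3=n_0(\max\chi-\min\chi)$. Fix positive integers $j,q,D$ with
\[
cj>C_2+1,\qquad q=j^N,\qquad D\ge qC_3 .
\]
None of these data depend on $M$.

By Lemma \ref{lemma sections}, there is a section $a$ of $\mathcal{M}$ over $U$ such that $a/u$ generates $\mathcal{M}$ at $\red(y)$ and $\sup_U|a|\le e^{C_3}|a(y)|$. The quotient $a/\tau$ is an analytic function on $U_M$. By Lemma \ref{lemma split}, we may regard $V$ as an open subset of $U_M$. As in Proposition \ref{prop minus G}, there are forms $p_0,\dots,p_q$ of degree $D$, not all zero, such that
\[
R=\sum_{i=0}^q t^Dp_i\cdot(a/\tau)^i\in\cO(U_M)
\]
vanishes to order at least $jD$ at $o$. Let $\mu=\max_i|(t^Dp_iu^i)(y)|>0$. We have
\[
\sup\nolimits_V|R|\le e^{C_2D+qC_3}\mu\le e^{(C_2+1)D}\mu .
\]
As $U_M\to U$ is finite, some point $\hat y$ above $y$ lies in the closure of $\{z^{\delta'}:z\in S_c\}$. Therefore
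\[
|R(\hat y)|\le e^{-cjD}\sup\nolimits_V|R|<\mu .
\]

The element $\beta=(a/u\tau)(\hat y)$ of $\cH(\hat y)$ has absolute value one. By the last inequality, its reduction $\tilde\beta$ is a root of a nonzero polynomial of degree at most $q$. The coefficients are reductions of quotients of elements of the $k$-vector space $\mathcal{P}\subset\cH(y)$ spanned by the $(t^Dpu^i)(y)$, with $\deg p=D$ and $i\le q$.

The space $\mathcal{P}$ is finite dimensional, so its graded reduction is finite dimensional over that of $k$. The reductions of quotients of elements of $\mathcal{P}$ therefore lie in a finitely generated extension $\mathbb{F}$ of $\tilde k(Z_x)$ inside $\widetilde{\cH(y)}$. This field does not depend on $M$. Let $q'<\infty$ be the degree over $\tilde k(Z_x)$ of its algebraic closure in $\mathbb{F}$.

By construction, $\tilde k(Z_x)(\tilde\beta)$ is the function field of a component of the \'etale cover of $Z_x^\nu$ defined by $M$. Its degree over $\tilde k(Z_x)$ is the order of $M$ in $\Pic(Z_x^\nu)$. The minimal polynomial of $\tilde\beta$ over $\mathbb{F}$ has degree at most $q$, and its coefficients are algebraic over $\tilde k(Z_x)$. So this order is at most $qq'$, a contradiction.
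\end{proof}

\begin{cor}\label{cor convex}
The space $V$ is $\sigma$-compact, and $\widehat K_V$ is compact for every compact set $K\subset V$.
\end{cor}

\begin{proof}
Let $c$ be given by Lemma \ref{lemma schwarz} for the closure of $\Gamma_{\delta'}K$. For $x\in\widehat K_V$ and $\gamma\in\Gamma_{\delta'}$ we have $|a(\gamma x)|\le\sup_K|a\circ\gamma|$. Since $x^{\delta'}$ lies in the closure of $\Gamma_{\delta'}x$, it follows that
\[
\widehat K_V\subseteq S_c\cap\widehat K_U .
\]
The right-hand side is a compact subset of $V$, by Propositions \ref{prop hull}(i) and \ref{prop closed}. The same inclusion shows that $V$ is the union of the sets $S_{1/n}$. These are closed in the $\sigma$-compact space $U$.
\end{proof}

\subsection{Proof of Theorem \ref{thm b} for the strongly pluriharmonic locus}

Exhaust $\Omega$ by a sequence of nef tubes. Every compact subset of $\Omega_s$ lies in a connected compact subset containing $o$. So the corresponding open sets $V$ exhaust $\Omega_s$, which is $\sigma$-compact by Corollary \ref{cor convex}.

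We check the hypothesis of Lemma \ref{lemma criterion}. Let $K\subset\Omega_s$ be compact and connected. We may assume that $o\in K$. Let $K^*\subset\Omega$ be given by Proposition \ref{prop hull}. Fix a nef tube $U_0\supseteq K^*$, and let $V_0$ be the component of $\cF_s(G)\cap U_0$ containing $o$. The hull $\widehat K_{V_0}$ is a compact subset of $\Omega_s$.

Let $K'\supseteq K$ be a connected compact subset of $\Omega_s$. Take $U\supseteq K'$ as in Proposition \ref{prop hull}, and let $V\supseteq K'$ be the corresponding component. By Corollary \ref{cor convex} and Lemma \ref{lemma polyhedra}, there is an affinoid domain $W$ with $K'\subseteq W\subseteq V$.

The hull $\widehat K_W$ is connected, and it lies in $K^*\cap\cF_s(G)$. Hence it lies in $V_0$. Every element of $\cO(V_0)$ is then a uniform limit on $\widehat K_W$ of elements of $\cO(W)$, so that
\[
\widehat K_W\subseteq\widehat K_{V_0}.
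\]
The right-hand side does not depend on $K'$. By Lemma \ref{lemma criterion}, $\Omega_s$ is Stein. \qed

\section{Applications to dynamics}\label{section dynamics}

Let $f$ be an endomorphism of $\PN$ of degree $d\ge2$, with homogeneous lift $F$.

\subsection{Proof of Theorem \ref{thm a}}

The $\Q$-FS metrics $d^{-n}\log|F^n|$ converge uniformly to $G_f$, see \cite{KS} and \cite[\S 7]{RV}. Thus $G_f$ is semipositive. By definition $\Fph(f)=\cF(G_f)$ and $\Fh(f)=\cF_s(G_f)$, so Theorem \ref{thm b} applies. \qed

\subsection{Proof of Theorem \ref{thm c}}

Let $\Omega$ be a connected smooth Stein space of dimension $N\ge2$. By Serre duality \cite{vdP,Beyer} we have $H^1_c(\Omega,\cO)=0$. Hence an analytic function defined outside a compact subset of $\Omega$ agrees with a global function outside a larger compact subset. If the function takes only the values $0$ and $1$, the global function is idempotent by the identity principle, and so it is constant.

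Let $J$ be one of the two Julia sets. Suppose that it is covered by two disjoint open sets $O_0$ and $O_1$ that both meet it. Let $\iota$ be the function equal to $i$ on $O_i$. The complement of $O_0\cup O_1$ is a compact subset of the Fatou set. It meets finitely many Fatou components, and its intersection with each of them is compact.

By Theorem \ref{thm a} and the previous paragraph, on each of these components $\iota$ is constant outside a compact subset. Redefine $\iota$ to be this constant on the whole component. We obtain a locally constant function on $\PN$ that is not constant, which is absurd. \qed

\subsection{Proof of Theorem \ref{thm d}}

We use the Montel theorem of \cite{RV}: on a space $Y$ as in the statement, every sequence of analytic maps to a strictly affinoid space has a subsequence converging pointwise to a continuous map. As in \cite{Ueda,RV}, the idea is to find bounded lifts. The line bundles $g_n^*\cO(1)$ need not be trivial on a common neighbourhood of a point, so we trivialize their norms instead.

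By a diagonal extraction, it suffices to work near one point. This point lies in the interior of a strictly affinoid neighbourhood $Y_0$. Pointwise convergence, and continuity of the limit, can be checked after a finite surjective base change. By Noether normalization we may therefore assume that $Y_0$ is normal and connected, with a finite surjective map $\pi$ to a closed unit polydisk that induces a normal extension of fraction fields. Let $\mathfrak{G}$ be the automorphism group of this extension, and $q$ its inseparable degree. The interior of $Y_0$ is the union of the preimages under $\pi$ of the residue polydisks. We work on one such preimage $Y_1$, which is boundaryless and $\sigma$-compact.

Let $g:Y_0\to\Fph(f)$ be analytic. The line bundle
\[
L=\bigotimes_{\sigma\in\mathfrak{G}}(g\circ\sigma)^*\cO(q)
\]
is the pullback by $\pi$ of the norm of $g^*\cO(1)$. Line bundles on the closed polydisk are trivial, so $L$ has a $\mathfrak{G}$-invariant generator $s$. Give $L$ the metric induced by $G_f$. The function $\log|s|$ is pluriharmonic and $\mathfrak{G}$-invariant. The Shilov boundary of $Y_0$ is the fibre over the Gauss point, which is a single $\mathfrak{G}$-orbit. By (P2), $\log|s|$ is constant, and we scale $s$ so that this constant lies in $[0,1]$.

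Consider the map from $Y_0$ to a product of copies of $\PN$ whose components are the $g\circ\sigma$, each repeated $q$ times. Dividing its Segre coordinates by $s$ gives an analytic lift $\hat g$ to the affine cone over the Segre variety. Since $G_f-\log|\cdot|$ is bounded, we have
\[
C^{-1}\le|\hat g|\le C
\]
for a constant $C$ depending only on $f$ and $\deg\pi$.

By the Montel theorem, a subsequence of the lifts $\hat g_n$ converges pointwise on $Y_1$ to a continuous map. The limit takes values in the cone minus its vertex. Composing with the projection onto the factor indexed by $\sigma=\mathrm{id}$ finishes the proof. \qed

\end{document}
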